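\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\gim}{\gamma_{\mathrm{im}}}
\newcommand{\cim}{c_{\mathrm{im}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dA}{\dot{\mathcal{A}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}

\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Entropy under spectrally small deformations]{Robustness of topological entropy under spectrally small deformations}
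\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the topological entropy of area-preserving diffeomorphisms of a closed surface is lower semicontinuous for the Oh--Schwarz spectral distance, in every mapping class. In particular, the theorem of Alves, Meiwes and Sohn on deformations supported in disks of small area holds for all area-preserving diffeomorphisms, and barcode entropy is lower semicontinuous for the spectral distance in dimension two. The main step is to show that the spectral norm and the PSS-image spectral norm of Connery-Grigg define the same topology. We do this with an anisotropic curve shortening flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns how much topological entropy an area-preserving map of a surface can lose under a perturbation that is small only in a symplectic sense. Throughout, $(\Sigma,\omega)$ is a closed connected surface with an area form, diffeomorphisms are $C^\infty$, and $\Ham$ is the group of Hamiltonian diffeomorphisms of $(\Sigma,\omega)$.

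Alves, Meiwes and Sohn \cite[Theorem A]{AMS} proved that a Hamiltonian diffeomorphism loses arbitrarily little entropy under area-preserving perturbations supported in disjoint disks, once each disk has small enough area. They deduced this from the lower semicontinuity of $\htop$ on $\Ham$ for the PSS-image spectral norm $\gim$ of Connery-Grigg \cite{CG}. This norm lies between the Oh--Schwarz spectral norm $\gamma$ and the Hofer norm:
\[
\gamma\le\gim\le\|\cdot\|_{\mathrm{Hofer}} .
\]
Our main result replaces $\gim$ by $\gamma$ and removes the assumption that the perturbed map is Hamiltonian.

\begin{TheoremX}\label{thmA}
Let $\phi$ be a diffeomorphism of $\Sigma$ with $\phi^*\omega=\pm\omega$. For every $\varepsilon>0$ there is $\delta>0$ such that
\[
\htop(\psi\circ\phi)>\htop(\phi)-\varepsilon
\qquad\text{for all }\psi\in\Ham\text{ with }\gamma(\psi)<\delta .
\]
\end{TheoremX}

The first consequence extends \cite[Theorem A]{AMS} to every mapping class and every flux.

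\begin{cor}\label{cor:disks}
Let $\phi^*\omega=\pm\omega$ and $\varepsilon>0$. There is $A>0$ such that $\htop(\psi\circ\phi)>\htop(\phi)-\varepsilon$ whenever $\psi$ preserves $\omega$ and is supported in a disjoint union of open disks, each of area less than $A$.
\end{cor}

\c{C}ineli, Ginzburg, G\"urel and Mazzucchelli suggest that barcode entropy should be lower semicontinuous for the Hofer or the spectral distance; see the discussion of \cite[Problem 7.5]{CGGM}. On closed surfaces barcode entropy equals $\htop$ \cite{CGG}. Theorem~\ref{thmA} therefore gives the stronger, spectral, form of this conjecture in dimension two.

\begin{cor}
Barcode entropy is lower semicontinuous on $\Ham$ for the spectral distance.
\end{cor}

\subsection{Braids and spectral norms}

Let $\Y$ and $\Y'$ be finite invariant sets of diffeomorphisms $\phi$ and $\phi'$. The pairs $(\Y,\phi)$ and $(\Y',\phi')$ have the same \textbf{braid type} if there is a homeomorphism $k$ isotopic to the identity such that $k(\Y)=\Y'$ and $k^{-1}\phi'k$ is isotopic to $\phi$ relative to $\Y$. As in \cite{AM,Hu,AMS}, the entropy statement follows from the stability of braid types.

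\begin{TheoremX}\label{thmB}
Let $\phi^*\omega=\omega$, and let $\Y$ be a finite set of nondegenerate fixed points of $\phi$. There is $\delta>0$ with the following property. If $\psi\in\Ham$, $\gamma(\psi)<\delta$, and all fixed points of $\phi\psi$ are nondegenerate, then $\phi\psi$ has a set $\Y'$ of fixed points such that $(\Y',\phi\psi)$ has the braid type of $(\Y,\phi)$.
\end{TheoremX}

The braid isotopies of \cite{AMS} consist of holomorphic cylinders, which are obtained by gluing PSS planes into pairs of pants. This works for $\gim$ because the cycles that define $\gim$ are counts of such planes. A cycle that realizes $\gamma$ need not come with any planes. We overcome this by comparing the two norms.

\begin{TheoremX}\label{thmC}
For every $\eta>0$ there is $\delta>0$ such that $\gamma(\psi)<\delta$ implies $\gim(\psi)<\eta$. Hence $\gamma$ and $\gim$ define the same topology on $\Ham$.
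\end{TheoremX}

To prove Theorem~\ref{thmC} we deform $\psi$ to a $C^0$-small map, along a path that may be very long for the Hofer metric. We cover $\Sigma$ by small round disks and move the $\psi$-images of their boundaries by a curve shortening flow. On these curves the Hamiltonian of the deformation is, up to a bounded error, minus the angle through which the derivative of the map rotates. This angle can be arbitrarily large. However, it is controlled at orbits of Conley--Zehnder index $2$, and these are the orbits that carry the spectral invariants. It follows that $\gim$ changes at a bounded rate, up to a small error (Proposition~\ref{prop:slow}). On the other hand, if $\gamma(\psi)$ is small, the flow quickly pulls the image of each disk away from all distant disks (Proposition~\ref{prop:sep}).

\begin{rem}
We do not decide whether $\gamma=\gim$. For this reason our $\delta$ in Theorem~\ref{thmB} is not the explicit action gap that \cite{AMS} obtain for $\gim$. Our methods are two-dimensional.
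\end{rem}

\subsection{Related developments}

Braid stability and lower semicontinuity of entropy for the Hofer distance are due to Alves and Meiwes \cite{AM}. Hutchings \cite{Hu} extended them to all mapping classes, and Grunder \cite{Gr} proved a quantitative version that allows large Hofer perturbations. The relation between the Oh--Schwarz and PSS-image invariants is discussed in \cite[\S5.4]{CG}. They are known to agree for autonomous Hamiltonians on aspherical surfaces, by work of Humili\`ere, Le Roux and Seyfaddini \cite{HLS}.

Several of our tools have precedents. Section~\ref{sec:braid} follows \cite{AMS}, which builds on the continuation elements of Kislev and Shelukhin \cite{KS}. Our use of steep Hamiltonians supported in disks is related to Seyfaddini's spectral killers \cite{Se}. The behaviour of Floer theory under mean curvature flow was studied by Palmer and Woodward \cite{PW}. Alves and Mazzucchelli \cite{AMa} used curve shortening to prove stability of links of closed geodesics.

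\section{Background}

\subsection{Spectral invariants}

A Hamiltonian is a smooth function $H$ on $[0,1]\times\Sigma$. We write $\tau$ for its time variable, $\phi_H^\tau$ for its flow, and $\phi_H=\phi_H^1$. The letter $t$ is kept for deformations. Our conventions are
\[
\iota_{X_H}\omega=dH,\qquad
\A_H(\hat x)=\int_0^1H(\tau,x(\tau))\,d\tau+\omega(\hat x),
\]
where $\hat x$ is a contractible $1$-periodic orbit with a capping disk of area $\omega(\hat x)$. Thus the flow turns counterclockwise around a maximum. These are the conventions of \cite{AMS} for the form $-\omega$; reversing time shows that the norms below are the same for $\omega$ and $-\omega$. The Conley--Zehnder index of a critical point of a small Morse function is its Morse index. We let $H*G$ denote the Hamiltonian that runs $H$ and then $G$, after a reparametrization of time, and we put $\bar H(\tau,z)=-H(1-\tau,z)$.

Let $c(H)$ be the spectral invariant of the fundamental class, with $\Z_2$ coefficients \cite{Sc,Oh}. If $H$ is nondegenerate, each regular PSS datum defines a Floer cycle of index $2$ by counting rigid planes. This cycle represents the fundamental class, and $\cim(H)$ is the least action of a cycle of this form \cite{CG}. The invariant $\cim$ extends to all $H$ by continuity. We put $\gamma(H)=c(H)+c(\bar H)$ and $\gim(H)=\cim(H)+\cim(\bar H)$. The norms of $\psi\in\Ham$ are the minima over all $H$ generating $\psi$.

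We use the following known properties, in which $c_*$ stands for either $c$ or $\cim$. See \cite{Sc,Oh} for $c$, and \cite{CG} and \cite[\S2.4]{AMS} for $\cim$.
\begin{itemize}
\item[(S1)] $c_*$ is Lipschitz for the uniform norm. Moreover $c(0)=0$, and $c(H)-c(G)\le\int_0^1\max(H-G)\,d\tau$.
\item[(S2)] $c_*(H)$ depends only on the class of the flow in $\widetilde{\Ham}$ and on $\int_0^1\int_\Sigma H\omega\,d\tau$. It is invariant under symplectic conjugation, and $c_*(H*G)\le c_*(H)+c_*(G)$.
\item[(S3)] If $H$ is nondegenerate, $c_*(H)$ is the action of a capped orbit of index $2$.
\item[(S4)] If $H$ is supported in an open set, and each component of this set is displaced from itself by $\phi_G$, then $\cim(H)\le\|G\|_{\mathrm{Hofer}}$.
\item[(S5)] $\gim(\psi)\to0$ as $\psi\to\id$ in the $C^0$-topology.
\item[(S6)] If $H$ is autonomous and has no nonconstant contractible orbit of period at most $1$, then $c(H)=\max H$; see \cite{Us}.
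\end{itemize}

\subsection{Rotation angles and carriers}

Fix a metric of constant curvature $K$ with area form $\omega$. For an oriented curve we write $s$ for arclength, $\vv$ for the unit tangent, $\nn$ for the left unit normal, and $\kappa$ for the geodesic curvature. Boundaries of disks are oriented counterclockwise.

For $0\ne v\in T_z\Sigma$, let $\mathrm{rot}_H(v)$ be the total angle through which $d\phi_H^\tau(v)$, $\tau\in[0,1]$, turns relative to parallel transport. Put
\[
\Theta_H(v)=\mathrm{rot}_H(v)-K\int_0^1H(\tau,\phi_H^\tau(z))\,d\tau .
\]
If $z$ is the initial point of a capped orbit $\hat x$, let $\rho_{\hat x}(v)$ be the total angle measured instead in a unitary trivialization over the capping.

\begin{lem}\label{lem:rot}
\begin{itemize}
\item[(a)] $\Theta_{H*G}(v)=\Theta_H(v)+\Theta_G(d\phi_Hv)$. If $v,v'$ have the same base point, then $|\Theta_H(v)-\Theta_H(v')|\le\pi$.
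\item[(b)] Along any curve, $\phi_H^*(\kappa\,ds)=\kappa\,ds+d\big(\Theta_H(\vv)\big)$.
\item[(c)] For a capped orbit, $\Theta_H(v)=\rho_{\hat x}(v)-K\A_H(\hat x)$.
\end{itemize}
\end{lem}

\begin{proof}
Additivity is clear. The bound in (a) holds because the maps $d\phi_H^\tau$ preserve the cyclic order of directions and commute with $-1$. The connection form on the unit tangent bundle has differential $-K\omega$. Apply Stokes' theorem to the rectangle swept out by the unit tangents of $\phi_H^\tau(e)$, where $e$ is an arc. Since $\omega(\partial_s,X_H)=-dH(\partial_s)$, this gives (b). Stokes' theorem on the capping gives $\rho_{\hat x}=\mathrm{rot}_H+K\omega(\hat x)$, which is (c).
\end{proof}

A nondegenerate orbit of index $2$ has $\rho_{\hat x}(v)\in(0,2\pi)$ for all $v$; this is the description of the index by winding intervals \cite{HWZ}. For any $H$, we call $\hat x$ a \textbf{carrier} of $c_*(H)$ if $\A_H(\hat x)=c_*(H)$ and $\rho_{\hat x}(v)\in[0,2\pi]$ for all $v$. Under $C^\infty$-convergence of Hamiltonians, carriers subconverge to carriers. In particular, by (S3), carriers always exist.

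\begin{lem}\label{lem:der}
Let $G^t$, $t\in[0,T]$, be a smooth family of Hamiltonians. For an orbit $x$ of $G^t$ put $\dA(x)=\int_0^1\partial_tG^t(\tau,x(\tau))\,d\tau$. Let $\dA_{\min}(t)$ and $\dA_{\max}(t)$ be the extreme values of $\dA$ on the carriers of $c_*(G^t)$. Then
\[
\int_0^T\dA_{\min}(t)\,dt\le c_*(G^T)-c_*(G^0)\le\int_0^T\dA_{\max}(t)\,dt .
\]
\end{lem}

\begin{proof}
Take a finite-dimensional space of functions $Q$ whose differentials span every cotangent space. By the theorems of Sard and Fubini, for almost every small $Q$ the Hamiltonian $G^t*Q$ is nondegenerate for almost every $t$. Near such a $t$ there are finitely many capped orbits of index $2$. They depend smoothly on $t$, and their actions have derivative $\dA$. The function $c_*(G^t*Q)$ is Lipschitz in $t$ and always equals one of these actions. So at almost every $t$ its derivative is $\dA(x)$ for a carrier $\hat x$. Integrate, let $Q\to0$, and apply Fatou's lemma.
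\end{proof}

\subsection{Curve shortening}

We use the following theorem of Angenent \cite{An} and Oaks \cite{Oa}; see also \cite[\S2.4]{DMMS}.

\begin{thm}\label{thm:AO}
Let $V_1>0$ and $V_0$ be smooth functions on the unit tangent bundle of $\Sigma$, with $V_1(-v)=V_1(v)$ and $V_0(-v)=-V_0(v)$. Consider the motion of curves with velocity $(V_1(\vv)\kappa+V_0(\vv))\,\nn$.
\begin{itemize}
\item[(a)] A smooth embedded closed curve evolves through smooth embedded curves, either for all time or until it shrinks to a point.
\item[(b)] For two distinct solutions, the number of intersection points is finite at positive times and nonincreasing. It drops strictly across each time at which the solutions are tangent.
\end{itemize}
\end{thm}

\section{Proof of the main theorems}

\subsection{Plateau Hamiltonians}\label{sec:plateau}

Let $\chi:\R\to[0,1]$ be the smooth function that is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, and has $\chi'(x)$ proportional to $\exp(-1/(x(1-x)))$ on $(0,1)$.

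Let $D(t)$, $t\in[0,T]$, be a smooth family of closed disks of area less than $\Area(\Sigma)/4$, whose boundaries move with velocity $V\nn$. Let $d_t$ be the signed distance to $\partial D(t)$, positive inside. For small $\sigma>0$, the \textbf{plateau} of height $M(t)>0$ on $D(t)$ is the autonomous Hamiltonian
\[
F=F^t=M(t)\,\chi(d_t/\sigma).
\]
Its \textbf{layer} is $\{0\le d_t\le\sigma\}$.

A trajectory of $F$ is either constant, with trivial linearized flow, or runs counterclockwise along a level curve in the layer. Let $e$ be its projection to $\partial D(t)$. This arc may cover the boundary several times, and it is trivial for a constant trajectory. Let $v$ be tangent to the level curve, or arbitrary for a constant trajectory. Then $\Theta_F(v)+KF$ is the integral of the geodesic curvature along the trajectory. By Gauss--Bonnet, each full turn contributes at least $\pi$. Hence, for a fixed family $D(t)$, $M(t)$:
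\begin{itemize}
\item[(P1)] $\Theta_F$ is bounded below independently of $\sigma$. An upper bound for $\Theta_F$ gives a bound for the length of $e$ that is independent of $\sigma$.
\end{itemize}
The speed of the trajectory is $|\nabla F|$, and $\partial_td_t=-V$. This gives:
\begin{itemize}
\item[(P2)] As $\sigma\to0$, uniformly for trajectories of bounded length,
\[
\Theta_F(v)=\int_e\kappa\,ds-KF+o(1),\qquad
\int_0^1\partial_tF\,d\tau=\frac{\dot M}{M}F-\int_eV\,ds+o(1).
\]
\end{itemize}
Finally, we differentiate the length $M\chi'/\sigma$ of the trajectory with respect to $d_t$ and obtain:
\begin{itemize}
\item[(P3)] In the frame $(\vv,\nn)$ of the level curve, the linearized flow fixes $\vv$. At time $1$ it sends $\nn$ to $\nn+\lambda\vv$, where $\lambda=M\chi''(d_t/\sigma)/\sigma^2+\int\kappa\,ds$.
\end{itemize}

\subsection{A flow adapted to a net of circles}\label{sec:flow}

Fix $r>0$ so small that balls of radius $10r$ are convex disks of area less than $\Area(\Sigma)/4$. Choose $r/4$-separated points $o_i$ such that the balls $B(o_i,r/2)$ cover $\Sigma$. Let $D_i$ be the closed ball of radius $r$ about $o_i$. After moving the centers slightly, the circles $\partial D_i$ are in \textbf{general position}: they are pairwise transverse and have no triple points.

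The graph $\Gamma=\bigcup\partial D_i$ is connected, because overlapping disks of equal radius have intersecting boundaries. Each face of $\Gamma$ lies in some $D_i$, so the faces are disks and $H_1(\Gamma)\to H_1(\Sigma)$ is onto. We also divide the centers into $m$ classes, each of which is $20r$-separated. By a packing argument, $m$ can be bounded independently of $r$.

Let $R_j$ be the distance from $o_j$. Choose $w\in(0,r/20)$ and $\beta\in(0,1/10)$ so that, wherever two of the annuli $N_j=\{|R_j-r|\le3w\}$ overlap, their foliations by concentric circles make an angle of at least $8\beta$. Fix a cutoff $0\le\zeta\le1$ that is supported in $(r-3w,r+3w)$ and equals $1$ on $[r-2w,r+2w]$.

The flow depends on one more parameter $\alpha\in(0,\beta)$, which will be chosen after $\psi$. Take a smooth, odd, $\pi$-periodic function $g$, supported in $(-4\beta,4\beta)+\pi\Z$, with
\[
g(\alpha)=\beta,\qquad |g|\le\beta,\qquad g'\ge-\tfrac12 .
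\]
For a unit vector $v$ over $N_j$, let $\theta_j(v)$ be the angle from the concentric circle to $v$. Define
\[
f=\sum_jf_j,\qquad f_j(v)=\zeta(R_j)\,g(\theta_j(v)).
\]
The $f_j$ have disjoint supports in the unit tangent bundle. Hence $|f|\le\beta$, and the derivative of $f$ along the fibers is at least $-\frac12$. Also $f(-v)=f(v)$, and $f$ vanishes on vectors tangent to the concentric circles in $N_j$. Since $\theta_j+f$ increases along each fiber,
\begin{equation}\label{eq:jump}
\beta\le\theta_j+f\le\pi-\beta
\qquad\text{if }|R_j-r|\le2w\text{ and }\alpha\le\theta_j\le\pi-\alpha .
\end{equation}
We move curves with velocity $V\nn$, where
\begin{equation}\label{eq:flow}
V=\kappa+\partial_s\big(f(\vv)\big).
\end{equation}
Theorem~\ref{thm:AO} applies to this equation. The concentric circles in $N_j$ move by ordinary curve shortening. The purpose of $f$ is \eqref{eq:jump}: a crossing with one of these circles at a very small angle will act like a crossing at a definite angle.

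\begin{lem}\label{lem:length}
The length $L$ of a closed solution of \eqref{eq:flow} satisfies $\dot L\le C_0L$, where $C_0$ does not depend on $\alpha$.
\end{lem}

\begin{proof}
In $N_j$ we have $\kappa=\partial_s\theta_j+k_j\cos\theta_j$, where $k_j$ is the curvature of the concentric circles. Integrating by parts,
\[
\int\kappa\,\partial_sf_j\,ds
=\int\partial_s\theta_j\,\big(\zeta g'\,\partial_s\theta_j+g\,\partial_s\zeta\big)\,ds-\int f_j\,\partial_s(k_j\cos\theta_j)\,ds .
\]
This is at least $-\frac12\int_{\{\vv\in\operatorname{supp}f_j\}}\kappa^2\,ds-C\int(1+|\kappa|)\,ds$, with $C$ independent of $\alpha$. The supports are disjoint, so
\[
\dot L=-\int\kappa V\,ds\le-\tfrac12\int\kappa^2\,ds+C'\int(1+|\kappa|)\,ds\le C_0L .\qedhere
\]
\end{proof}

The flow changes the areas of the faces. The next proposition shows that, after a controlled correction $\mu_t$ in the domain, it is induced by a Hamiltonian isotopy.

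\begin{prop}\label{prop:flow}
There are $T_0,C_1>0$, depending only on $\Gamma$, with the following property. For all $\psi\in\Ham$ and all $\alpha$, the solutions $B_i(t)$ of \eqref{eq:flow} with $B_i(0)=\psi(\partial D_i)$ exist on $[0,T_0]$. There are smooth paths $\psi_t\in\Ham$ and $\mu_t\in\mathrm{Diff}(\Sigma)$, with $\psi_0=\psi$ and $\mu_0=\id$, such that the following hold.
\begin{itemize}
\item[(a)] $B_i(t)$ is the boundary of $D_i(t):=\psi_t\mu_t(D_i)$. The map $\mu_t$ moves points by less than $r$ and distorts areas by a factor less than $2$.
\item[(b)] Let $G^t$ be a smooth family of Hamiltonians with $\phi_{G^t}=\psi_t$, and put $P_t(z)=\int_0^1\partial_tG^t(\tau,\phi^\tau_{G^t}(z))\,d\tau$. Then there is a continuous function $b(t)$ with
\[
|P_t(z)+\Theta_{G^t}(v)-b(t)|\le C_1\qquad\text{for all }z\in\mu_t(\Gamma),\ 0\ne v\in T_z\Sigma .
\]
\end{itemize}
\end{prop}

\begin{proof}
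A path $\iota_t$ of embeddings of $\Gamma$ has a flux $u(t)\in H^1(\Gamma;\R)$, defined by $u(0)=0$ and $\dot u=[\omega(\partial_t\iota_t,d\iota_t\,\cdot)]$. It is invariant under homotopies of the path with fixed ends. Choose vector fields whose fluxes through $\Gamma$ form a basis of $H^1(\Gamma;\R)$, and exponentiate their linear combinations. The inverse function theorem gives a closed ball $U$ about $0$ and a smooth family of diffeomorphisms $\mu^u$, $u\in U$, such that $\mu^0=\id$ and $\mu^u|_\Gamma$ has flux $u$. We shrink $U$ so that all $\mu^u$ satisfy the bounds in (a).

\emph{Construction of the paths.} Suppose that on $[0,t_1]$ the curves $B_i(t)$ exist and are in general position. Isotopy extension gives diffeomorphisms $\Phi_t$ with $\Phi_0=\psi$ and $\Phi_t(\partial D_i)=B_i(t)$. Let $u(t)$ be the flux of $\Phi_t|_\Gamma$, so that $\dot u$ is the class of $-V\,ds$. Suppose also that $u(t)\in U$ on $[0,t_1]$, and put $\mu_t=\mu^{u(t)}$.

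Cartan's formula gives $\Phi_t^*\omega-\mu_t^*\omega=d\lambda_t$, where $\lambda_0=0$ and the class of $\lambda_t|_\Gamma$ is the difference of the two fluxes. This class is zero. After subtracting an exact form, we may assume that $\lambda_t$ vanishes on vectors tangent to $\Gamma$. The Moser vector field of $\lambda_t$ is then tangent to every circle. We obtain a smooth path $\nu_t$, starting at the identity and preserving every edge, such that $\psi_t=\Phi_t\nu_t\mu_t^{-1}$ preserves $\omega$.

Let $X_t$ and $Y_t$ be the vector fields generating $\psi_t$ and $\mu_t$. Comparing normal velocities along the edges of $\mu_t(\Gamma)$ gives
\begin{equation}\label{eq:normal}
\psi_t^*(\iota_{X_t}\omega)=-\psi_t^*(V\,ds)-\iota_{Y_t}\omega .
\end{equation}
The right side is exact on $\mu_t(\Gamma)$, because the fluxes agree. Since $\Gamma$ carries $H_1(\Sigma)$, the closed form $\iota_{X_t}\omega$ is exact on $\Sigma$. So $\psi_t$ is Hamiltonian, and the left side of \eqref{eq:normal} is $dP_t$.

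\emph{Estimates.} By Lemma~\ref{lem:rot}(b), along each edge of $\mu_t(\Gamma)$ we have
\[
\psi_t^*(V\,ds)=d\big(\Theta_{G^t}(\vv)\big)+\kappa\,ds+d\big(f(\vv_{B})\big),
\]
where $\vv_B$ is the unit tangent of the image edge. The last two terms have uniformly bounded integrals, because $\mu_t$ lies in a fixed compact family and $|f|\le1$. At a vertex, $\Theta_{G^t}(\vv)$ changes by at most $\pi$ from one edge to another. Summing around cycles gives $|\dot u|\le C$, with $C$ depending only on $\Gamma$. Hence $Y_t$ is uniformly bounded. Summing \eqref{eq:normal} along paths in the connected graph $\mu_t(\Gamma)$ now gives (b).

\emph{Existence time.} Choose $T_0$ so that $CT_0$ is less than the radius of $U$. Let $t_*\le T_0$ be the supremum of the times $t_1$ as above. For $t<t_*$ the faces of $\bigcup B_i(t)$ have the same areas as those of $\mu_t(\Gamma)$, and these are bounded below. So no curve shrinks to a point, and the solutions extend past $t_*$.

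We claim that they are in general position at $t_*$. Two of the curves initially meet in $0$ or $2$ points. If they are tangent at $t_*$, then by Theorem~\ref{thm:AO}(b) they met in two points before $t_*$ and are disjoint at times just after $t_*$. One of the four regions that they determine then has area tending to $0$ as $t\uparrow t_*$. Similarly, a triple point of pairwise transverse curves at $t_*$ is the limit of triangles whose areas tend to $0$. Both are impossible, since these regions are unions of faces. General position is an open condition and $u(t_*)$ is interior to $U$, so the construction extends to $[0,T_0]$.
\end{proof}

\subsection{The flow changes the PSS-image norm slowly}

\begin{prop}\label{prop:slow}
If $T\le T_0$ and $|K|T\le1$, then
\[
\gim(\psi)\le3\gim(\psi_T)+C_2r^2+C_3T .
\]
Here $C_2$ depends only on the metric, and $C_3$ only on the metric and $\Gamma$.
\end{prop}

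\begin{proof}
Choose a smooth family $G^t$ with $\phi_{G^t}=\psi_t$ and $\gim(G^T)=\gim(\psi_T)$. For $k=1,\dots,m$, let $F_k^t$ be the sum of the plateaus of height $M(t)=M_0e^{Kt}$ on the disks $D_i(t)$ of the $k$-th class. Put
\[
\Psi^t=G^t*F_1^t*\dots*F_m^t .
\]
The support of $F_k^t\circ\psi_t$ lies in the balls $B(o_i,2r)$ of the $k$-th class. Each of these can be displaced inside $B(o_i,10r)$, simultaneously and with Hofer energy $O(r^2)$. By (S2) and (S4),
\begin{equation}\label{eq:close}
|\cim(\Psi^t)-\cim(G^t)|\le Cr^2,\qquad|\cim(\overline{\Psi^t})-\cim(\overline{G^t})|\le Cr^2,
\end{equation}
where $C$ depends only on the metric. In particular it does not depend on $M_0$ or $\sigma$.

Let $\hat x$ be a carrier of $\cim(\Psi^t)$, or the reverse of a carrier of $\cim(\overline{\Psi^t})$. Then $\hat x$ is a capped orbit of $\Psi^t$ with $|\rho_{\hat x}|\le2\pi$. By \eqref{eq:close} its action is bounded independently of $M_0$ and $\sigma$. Let $z=x(0)$.

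We claim that $\psi_t(z)$ lies in a layer if $M_0$ is large. Otherwise $\psi_t(z)$ is fixed by all the plateau flows, so $\hat x$ is a capped orbit of $G^t$ followed by a constant path. The disks $D_i(t)$ cover $\Sigma$, so the plateaus contribute at least $M(t)$ to the action. The actions of capped orbits of $G^t$ with $|\rho|\le2\pi$ are bounded, by Lemma~\ref{lem:rot}(c) if $K\ne0$ and by the isoperimetric inequality if $K=0$. This is a contradiction for large $M_0$, which we now fix.

By Lemma~\ref{lem:rot}(c), $\Theta_{\Psi^t}$ is bounded at $z$ independently of $\sigma$. By (P1), the arcs $e_1,\dots,e_m$ traced during the plateau stages have bounded length. As $\sigma\to0$, the claim shows that $z$ tends to $\mu_t(\Gamma)$. We can therefore apply (P2) and Proposition~\ref{prop:flow}(b). Since $\int_{e_k}V\,ds$ and $\int_{e_k}\kappa\,ds$ differ by at most $2\beta$, for small $\sigma$ we get
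\begin{align*}
\dA(x)&=P_t(z)+\sum_k\Big(KF_k^t-\int_{e_k}V\,ds\Big)+o(1)\\
&=b(t)-\Theta_{G^t}-\sum_k\Theta_{F_k^t}+O(1)
=b(t)+K\A_{\Psi^t}(\hat x)+O(1).
\end{align*}
The last equality uses Lemma~\ref{lem:rot}(a),(c). The terms $O(1)$ are bounded in terms of $C_1$ and $m$ only.

Apply Lemma~\ref{lem:der} to $\Psi^t$ and $\overline{\Psi^t}$ on all subintervals, and add. Reversing an orbit changes the signs of $\A$ and $\dA$, so $b(t)$ cancels. Thus the Lipschitz function $y(t)=\gim(\Psi^t)$ satisfies $|\dot y-Ky|\le C'$ almost everywhere, with $C'$ depending only on $C_1$ and $m$. Gronwall's inequality gives $y(0)\le3(y(T)+C'T)$. The proposition follows from \eqref{eq:close}.
\end{proof}

\subsection{The flow separates distant disks}

\begin{prop}\label{prop:sep}
There is $T_1\in(0,T_0]$, independent of $\psi$ and $\alpha$, with the following property. Suppose that $0<T\le T_1$ and $\gamma(\psi)<\beta T/2$. Then, for all sufficiently small $\alpha$,
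\[
D_i(T)\cap B(o_j,r/2)=\emptyset\qquad\text{whenever }d(o_i,o_j)\ge3r .
\]
\end{prop}

\begin{proof}
For $a\in[r-w,r+w]$, let $E_a(t)$ be the closed disk about $o_j$ that has radius $a$ at time $0$ and whose boundary moves by ordinary curve shortening. Take $T_1$ so small that all these radii stay in $[r-2w,r+w]$. Then $\partial E_a(t)$ solves \eqref{eq:flow}. Smaller circles shrink faster, so the derivative of the radius with respect to $a$ is at least $1$.

Choose $h_0>0$ with $4|K|h_0\le\beta$, such that $4h_0$ is less than the areas of all the disks $D_i(t)$ and all the annuli $E_r(t)\setminus E_{r-w/2}(t)$. This can be done independently of $\psi$ and $\alpha$. We require $T_1\le h_0/100$ and put
\[
h=h(t)=h_0-\pi t .
\]

Suppose that $D_i(T)$ meets $B(o_j,r/2)$, where $d(o_i,o_j)\ge3r$. Disjoint disks stay disjoint by Theorem~\ref{thm:AO}(b), so $D_i(t)$ meets $E_{r-w}(t)$ for all $t\le T$. By compactness, $D_i(t)\cap E_{r-w/2}(t)$ contains a ball of radius $\varrho>0$ independent of $t$. We will measure this intersection by a spectral invariant and show that it decreases too fast to survive until time $T$.

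\emph{Step 1: choice of a test disk.}
By Lemma~\ref{lem:length}, the curves $B_i(t)$ have length at most some $L$ that depends on $\psi$ but not on $\alpha$. Assume that $\alpha L/w\le\beta/30$. Call $(a,t)$ \emph{bad} if $B_i(t)$ meets $\partial E_a(t)$ somewhere at an angle at most $\alpha$, and \emph{good} otherwise. At such a point $|\partial_sR_j|\le\alpha$ along $B_i(t)$. So for each $t$ the bad values of $a$ have measure at most $\alpha L$. By Fubini's theorem we can fix $a\in[r,r+w]$ for which the bad times have measure at most $\beta T/30$.

Let $F_D^t$ and $F_E^t$ be the plateaus of height $h(t)$ on $D_i(t)$ and $E_a(t)$. Define
\[
I(t)=c(F_D^t*F_E^t)-h(t).
\]

\emph{Step 2: bounds for $I$.} We claim that for some $\eta_0>0$ and all small $\sigma$,
\begin{equation}\label{eq:I}
I(0)\le\gamma(\psi),\qquad I(t)\ge\eta_0\quad\text{for all }t\in[0,T].
\end{equation}
The function $F'=F_D^0\circ\psi$ is supported in $D_i$, which is disjoint from $E_a(0)$. So $c(F'*F_E^0)=c(F'+F_E^0)\le h_0$. Let $G$ generate $\psi$, with $\gamma(G)=\gamma(\psi)$. In the sense of (S2), $F_D^0*F_E^0$ is equivalent to
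\[
\bar G*(F'*F_E^0)*(\overline{F_E^0}*G*F_E^0).
\]
The triangle inequality and conjugation invariance give the first bound.

For the second, choose a radial function $F^-\le F_E^t$ that equals $h$ on $E_{r-w/2}(t)$ and has slope less than $1$ as a function of enclosed area. This is possible by the choice of $h_0$. Choose also a radial bump $F^0\le F_D^t$ with the same slope bound, supported in the ball of radius $\varrho$ found above, of height $\eta_0>0$ independent of $t$ and $\sigma$. The two flows commute, and $F^0+F^-$ satisfies the hypothesis of (S6). Hence $c(F_D^t*F_E^t)\ge c(F^0+F^-)=h+\eta_0$.

\emph{Step 3: a rough bound at all times.}
Let $\hat x$ be a carrier of $c(F_D^t*F_E^t)$. Its action $\A$ lies in $[0,2h]$ by (S1). By Lemma~\ref{lem:rot}(c) and (P1), the arcs $e_D$ and $e_E$ of its two stages have bounded length. Write
\[
\mathcal K=\int_{e_D}\kappa\,ds+\int_{e_E}\kappa\,ds,
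\]
and let $\chi_D,\chi_E\in[0,1]$ be the values of $F_D^t/h$ and $F_E^t/h$ on the two stages. By (P2) and Lemma~\ref{lem:rot}, $\mathcal K$ differs from $\rho_{\hat x}+K(h\chi_D+h\chi_E-\A)$ by at most $\pi+o(1)$. So for small $\sigma$,
\begin{equation}\label{eq:K}
-\pi-1\le\mathcal K\le3\pi+1 .
\end{equation}
Let $f_0$ and $f_1$ be the values of $f(\vv)$ at the beginning and the end of $e_D$. Since $f$ vanishes along $\partial E_a(t)$ and $\dot h=-\pi$, (P2) gives
\begin{equation}\label{eq:dA}
\dA(x)=-\pi(\chi_D+\chi_E)-\mathcal K+f_0-f_1+o(1).
\end{equation}
Thus $\dA(x)+\pi\le10$ for small $\sigma$, uniformly in $t$. By Lemma~\ref{lem:der} and \eqref{eq:I}, $I(t)\le\gamma(\psi)+10T\le h/2$. Every carrier therefore has
\begin{equation}\label{eq:window}
h+\eta_0\le\A\le3h/2 .
\end{equation}

\emph{Step 4: a sharp bound at good times.} Fix a good time $t$. We claim that
\begin{equation}\label{eq:sharp}
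\limsup_{\sigma\to0}\dA_{\max}(t)+\pi\le-\beta .
\end{equation}
Take a sequence of carriers with $\sigma\to0$. Pass to a subsequence along which $e_D$, $e_E$, $\chi_D$, $\chi_E$ and $\A$ converge, and use the same letters for the limits.

Suppose first that one of the limit arcs has length zero. Then the other consists of $n\ge0$ full turns around one of the two disks, and $n\le3$ by \eqref{eq:K}. If $A$ is the area of that disk, then
\[
\A\equiv h\chi_D+h\chi_E+nA\pmod{\Area(\Sigma)} .
\]
If $n\ge1$, the right side lies strictly between $2h$ and $\Area(\Sigma)$. If $n=0$, both speeds $h\chi'/\sigma$ tend to $0$, so $\chi_D,\chi_E\in\{0,1\}$. Each case contradicts \eqref{eq:window}.

So both limit arcs have positive length. The arc $e_D$ runs from a point $q_0$ to a point $q_1$ of $B_i(t)\cap\partial E_a(t)$, and $e_E$ runs back from $q_1$ to $q_0$. Let $\theta_0,\theta_1\in(\alpha,\pi-\alpha)$ be the angles from the tangent line of $\partial E_a(t)$ to that of $B_i(t)$ at these points.

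In each stage $\chi'$ is comparable to $\sigma$, so again $\chi_D,\chi_E\in\{0,1\}$. Near the ends of $(0,1)$ we have $|\chi''|\ge\chi'$. Hence the shear $\lambda$ in (P3) tends to $+\infty$ if the limit value of $\chi$ is $0$, and to $-\infty$ if it is $1$. In the limit, each stage therefore turns any vector transverse to its curve until it first becomes tangent to that curve. Relative to the frame $(\vv,\nn)$, the turn is clockwise if $\chi=0$ and counterclockwise if $\chi=1$.

Start with a vector $v$ tangent to $\partial E_a(t)$ at $q_0$. The first stage turns it by $\theta_0-\pi+\pi\chi_D$ relative to the frame, and the second by $\pi\chi_E-\theta_1$. By Lemma~\ref{lem:rot}(c), in the limit,
\[
\rho(v)=\mathcal K+\theta_0-\theta_1-\pi+\pi(\chi_D+\chi_E)+K(\A-h\chi_D-h\chi_E).
\]
The vector $v$ returns to its own line, so $\rho(v)\in\pi\Z$. If we rotate the initial vector slightly counterclockwise, the limiting final direction does not change, so $\rho$ strictly decreases. As $\rho\ge0$ for all vectors, it follows that $\rho(v)\ge\pi$. Substituting in \eqref{eq:dA} and using \eqref{eq:jump}, we obtain
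\[
\lim\dA(x)+\pi\le-\pi+(\theta_0+f_0)-(\theta_1+f_1)+2|K|h\le-2\beta+2|K|h\le-\beta .
\]
This proves \eqref{eq:sharp}.

\emph{Step 5: conclusion.} By Lemma~\ref{lem:der} and \eqref{eq:I},
\[
0<I(T)\le\gamma(\psi)+\int_0^T\big(\dA_{\max}(t)+\pi\big)\,dt .
\]
Let $\sigma\to0$. Steps 1, 3 and 4 and Fatou's lemma give
\[
0\le\gamma(\psi)-\beta T+(10+\beta)\frac{\beta T}{30}<\gamma(\psi)-\frac{\beta T}{2},
\]
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By (S5), we can choose $r$ so that $C_2r^2<\eta/3$ and so that $\gim<\eta/9$ on all Hamiltonian diffeomorphisms that move points by at most $6r$. Make the choices of Section~\ref{sec:flow}. Then choose $T\in(0,T_1]$ with $|K|T\le1$ and $C_3T<\eta/3$, and put $\delta=\beta T/2$.

Let $\gamma(\psi)<\delta$, and choose $\alpha$ as in Proposition~\ref{prop:sep}. Given $z\in\Sigma$, choose $i$ and $j$ with $z\in\mu_T(D_i)$ and $\psi_T(z)\in B(o_j,r/2)$. Since $\psi_T(z)\in D_i(T)$, we have $d(o_i,o_j)<3r$. Hence $d(z,\psi_T(z))\le6r$ for all $z$, and so $\gim(\psi_T)<\eta/9$. Proposition~\ref{prop:slow} gives $\gim(\psi)<\eta$.
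\end{proof}

\subsection{Braid isotopy in the mapping torus}\label{sec:braid}

Theorem~\ref{thmB} follows from Theorem~\ref{thmC} and the next proposition.

\begin{prop}
Theorem~\ref{thmB} holds with $\gim$ in place of $\gamma$.
\end{prop}

For Hamiltonian $\phi$, and $\Y$ in a single free homotopy class, this is \cite[Theorem B]{AMS}. We follow that proof. The changes needed in general are the coefficient ring and the intersection count. In this subsection $\Sigma$ is oriented by $-\omega$, in accordance with our sign convention.

\begin{proof}
Let $Y=\R\times\Sigma/((\tau+1,z)\sim(\tau,\phi(z)))$, and let $\omega_Y$ be the closed $2$-form induced by $\omega$. Let $G$ generate $\psi$ and vanish near $\tau=0,1$. Fixed points of $\phi$ and of $\phi\psi$ correspond to the closed orbits of $\partial_\tau$ and of $\partial_\tau+X_G$ that go once around $Y$. Floer cylinders are holomorphic sections of $\R\times Y\to\R\times S^1$.

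Fix an almost complex structure for $\phi$. There is $\Delta>0$ such that every nonconstant Floer cylinder of $\phi$ with an end in $\Y$ has energy at least $\Delta$. This remains true after small perturbations of the almost complex structure, and of $\phi$ away from $\Y$ \cite[\S2.4]{Hu}.

Suppose that $\gim(\psi)<\Delta$. Small perturbations change neither this inequality nor the braid types in question. So we may assume that $\phi$, $\psi$ and $\phi\psi$ have only nondegenerate fixed points, and that all Floer data are regular. Choose $G$, and PSS cycles $\xi$ for $G$ and $\bar\xi$ for $\bar G$, such that
\[
\A(\xi)+\A(\bar\xi)+\eta<\Delta\qquad\text{for some }\eta>0 .
\]

\emph{Step 1: chain maps.}
Let $Z$ range over the $2$-chains in $Y$ modulo boundaries, and put $\E(Z)=-\int_Z\omega_Y$. Let $\Lambda$ be the commutative ring of formal sums $\sum a_Ze^Z$, $a_Z\in\Z_2$, that have only finitely many terms with $\E(Z)$ below any given bound. Let $\CF(\phi)$ and $\CF(\phi\psi)$ be the Floer complexes over $\Lambda$, generated by fixed points. Each curve is weighted by the class $Z$ of its projection to $Y$. For a Floer cylinder of $\phi$, the number $\E(Z)$ is its energy. Nonconstant holomorphic spheres occur only when $\Sigma=S^2$, where they have Chern number at least $2$, so they do not affect the counts below.

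The bundle $\R\times Y$ is trivial over a disk in the base. Puncture this disk, and use flat Hamiltonian connections with monodromy $\psi^{\pm1}$ around the puncture. This gives the usual module operations of Hamiltonian Floer chains. When computing $Z$, we fill the puncture with the capping of the input orbit. The inputs $\xi$ and $\bar\xi$ define chain maps
\[
\mathfrak m:\CF(\phi)\to\CF(\phi\psi),\qquad\bar{\mathfrak m}:\CF(\phi\psi)\to\CF(\phi).
\]
We claim that
\begin{equation}\label{eq:homotopy}
\bar{\mathfrak m}\mathfrak m=1+dS+Sd,\qquad\text{where every term of $S$ has }\E>-\Delta .
\end{equation}

To see this, let $Q$ be a $C^2$-small perfect Morse function. Moving the two punctures together gives the associativity homotopy from $\bar{\mathfrak m}\mathfrak m$ to multiplication by the pair-of-pants product of $\bar\xi$ and $\xi$, taken in $\CF(Q)$. If $Q$ is small enough, the connections in this homotopy can be chosen with total curvature less than $\eta$. By the energy identity, its terms satisfy $\E\ge-\A(\xi)-\A(\bar\xi)-\eta$.

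The product represents the fundamental class. It therefore equals the maximum of $Q$, which is the only generator of index $2$. This generator is the PSS cycle of a datum with small curvature. Glue in that datum and deform the resulting connection linearly to the trivial one. We get a homotopy from multiplication by the maximum to the identity, whose terms satisfy $\E\ge-\eta$. The sum of the two homotopies is $S$. These are the homotopies of \cite[\S3.1.1]{AMS}; they are defined in the same way whatever the monodromy $\phi$ around the cylinder.

\emph{Step 2: choice of cylinders.}
Write $\Y=\{y_1,\dots,y_n\}$. By \eqref{eq:homotopy} and the choice of $\Delta$, the $\Y\times\Y$ block of $\bar{\mathfrak m}\mathfrak m$ is the identity matrix plus terms with $\E>0$. So the coefficient of $e^0$ in its determinant is $1$.

Expand this determinant by the Cauchy--Binet formula. We find distinct fixed points $y_1',\dots,y_n'$ of $\phi\psi$, a permutation $p$, and classes $Z_j,\bar Z_j$ with
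\[
\sum_j(Z_j+\bar Z_j)=0,
\]
such that $e^{Z_j}y_j'$ occurs in $\mathfrak m(y_j)$ and $e^{\bar Z_j}y_{p(j)}$ occurs in $\bar{\mathfrak m}(y_j')$.

Each of these finitely many terms is represented by a rigid punctured cylinder together with a rigid PSS plane. Glue all of them with the same large gluing parameter. We obtain sections $u_j$ of $\R\times Y$ from $y_j$ to $y_j'$ in the classes $Z_j$, all holomorphic for one almost complex structure. In the same way we obtain holomorphic sections $\bar u_j$ from $y_j'$ to $y_{p(j)}$ in the classes $\bar Z_j$.

\emph{Step 3: the cylinders are disjoint.}
Join the ends of all the $u_j$ and $\bar u_j$. The result is a closed immersed surface $C\subset S^1\times Y$, which is a multisection over the torus. Near the joins its sheets are disjoint. Since $\sum(Z_j+\bar Z_j)=0$, the K\"unneth formula gives $[C]=[S^1]\times\sum_j[y_j]$, where $[y_j]$ is the class of the orbit in $Y$. Hence $C\cdot C=0$.

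The normal bundle of $C$ is the vertical tangent bundle, which is pulled back from $Y$. So its Euler number on $C$ is also $0$. The self-intersection formula now shows that the algebraic number of double points of $C$ is $0$. By positivity of intersections there are none.

Thus the loops $u_j(s,\cdot)$, $s\in\R$, form an isotopy of braids in $Y$ from $\Y$ to $\Y'=\{y_j'\}$. It extends to a fiber-preserving ambient isotopy of $Y$, so $(\Y,\phi)$ and $(\Y',\phi\psi)$ have the same braid type.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA} and Corollary~\ref{cor:disks}}

For a finite invariant set $\mathcal P$ of a surface diffeomorphism $\phi$, let $\mathrm{Gr}(\mathcal P,\phi)$ be the exponential growth rate of the action of $\phi$ on $\pi_1(\Sigma\setminus\mathcal P)$. It depends only on the braid type, and $\mathrm{Gr}(\mathcal P,\phi^k)=k\,\mathrm{Gr}(\mathcal P,\phi)$. We use three known facts.
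\begin{itemize}
\item $\mathrm{Gr}(\mathcal P,\phi)\le\htop(\phi)$ \cite{Bo}.
\item If $\htop(\phi)>0$, it is the supremum of $\mathrm{Gr}(\mathcal P,\phi)$ over hyperbolic periodic orbits $\mathcal P$ \cite[Theorem B.1]{AM}.
\item $\htop$ is upper semicontinuous for the $C^\infty$-topology \cite{Yo,Ne}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We have $(\psi\phi)^2=\psi(\phi\psi\phi^{-1})\phi^2$, and $\gamma$ is invariant under conjugation by $\phi$. So we may replace $\phi$ by $\phi^2$ and assume that $\phi^*\omega=\omega$. We may also assume that $\htop(\phi)>0$.

Choose a hyperbolic periodic orbit $\mathcal P$ with $\mathrm{Gr}(\mathcal P,\phi)>\htop(\phi)-\varepsilon$, and let $k$ be its period. Let $\delta_0$ be given by Theorem~\ref{thmB} for $(\mathcal P,\phi^k)$, and suppose that $\gamma(\psi)<\delta_0/k$. Then $(\psi\phi)^k=\phi^k\psi'$, where $\psi'$ is a product of $k$ conjugates of $\psi$. In particular $\gamma(\psi')<\delta_0$.

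Approximate $\psi'$ in the $C^\infty$-topology by $\psi''\in\Ham$ such that $\phi^k\psi''$ has only nondegenerate fixed points. Theorem~\ref{thmB} gives $\htop(\phi^k\psi'')\ge k\,\mathrm{Gr}(\mathcal P,\phi)$. By upper semicontinuity the same bound holds for $\phi^k\psi'$. Dividing by $k$, we get $\htop(\psi\phi)>\htop(\phi)-\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disks}]
We use the rotation argument given for the sphere in \cite{AMS}. Assume that $A<\Area(\Sigma)/4$. The map $\psi$ is generated by a Hamiltonian supported in the interiors of finitely many disjoint smooth closed disks, each of area less than $A$ \cite[Appendix A]{AMS}.

Embed in $\Sigma$ a round Euclidean disk whose area $a$ is close to $\Area(\Sigma)$. By Moser's theorem, after a symplectic conjugation the small disks lie in disjoint sectors of this disk, each of area less than $A$. The rotation by $2\pi A/a$ displaces each sector from itself. It extends to a Hamiltonian diffeomorphism of $\Sigma$ of Hofer norm less than $2A$. By (S4), $\gamma(\psi)\le\gim(\psi)\le4A$. The corollary follows from Theorem~\ref{thmA}.
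\end{proof}

\end{document}
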